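\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mc}{\mathcal}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bp}{\mathbf p}

\begin{document}

\title[Rigidity of fractal invariant measures]{Rigidity of fractal invariant measures\\ for the Teichm\"uller flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be an ergodic invariant measure of the Teichm\"uller flow on a stratum of translation surfaces, whose conditional measures along the two horocycle flows have positive dimensions $s^+$ and $s^-$. We show that $\mu$ is carried by an immersed $\SL_2(\R)$-invariant linear manifold defined over a number field, and that its entropy equals $d-2+s^++s^-$, where $d$ is the complex dimension of that manifold. This extends the measure rigidity of Eskin and Mirzakhani to measures with no horocycle invariance.
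\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a stratum of translation surfaces of area one, with underlying surface $S$ and set of singularities $\Sigma$. Put $H^1:=H^1(S,\Sigma;\R)$ and $D:=\dim H^1$. A point $\omega\in X$ has local coordinates $\alpha=[\operatorname{Re}\omega]$ and $\beta=[\operatorname{Im}\omega]$ in $H^1$, subject to $\la\alpha,\beta\ra=1$, where $\la\cdot,\cdot\ra$ is the intersection form. The Teichm\"uller flow and the two horocycle flows are given by
\[
g_t(\alpha,\beta)=(e^t\alpha,e^{-t}\beta),\quad u^+_y(\alpha,\beta)=(\alpha+y\beta,\beta),\quad u^-_y(\alpha,\beta)=(\alpha,\beta+y\alpha).
\]
The unstable leaves of $g_t$ are obtained by fixing $\beta$, and the stable leaves by fixing $\alpha$. For an open set $O\subset X$ and $0<\delta\le1$ consider the sets
\begin{align*}
\widetilde{\mc E}(O)&:=\{\omega: g_t\omega\notin O\text{ for all large }t\},\\
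\mc E_\delta(O)&:=\Big\{\omega:\limsup_{T\to\infty}\frac1T\int_0^T1_{O^c}(g_t\omega)\,dt\ge\delta\Big\}
\end{align*}
of points which escape $O$ eventually or on average. Prompted by a question of Mirzakhani, Kleinbock and Mirzadeh \cite{KM1,KM2} bounded from above the Hausdorff dimension of the analogous sets in homogeneous spaces. For the Teichm\"uller flow, bounds of this kind are proved in \cite{AAEKMU}.

These arguments count Bowen boxes, so what they really estimate is entropy. Exceptional trajectories accumulate on singular invariant measures, and the dimension of such a measure depends on how its entropy is shared among directions with different rates of expansion. This raises two questions. Can the entropy be shared in an arbitrary way? If not, what do the exceptional measures look like?

We need some notation. From now on $\mu$ is an ergodic $g_t$-invariant probability measure on $X$, and $h(\mu)$ is its entropy. Its conditional measures along the orbits of $u^\pm$ have an almost everywhere constant pointwise dimension $s^\pm\in[0,1]$, which is positive exactly when they have no atoms (Lemma \ref{lem:s}).

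For a subspace $V\subset H^1$, take a connected component of the set of marked surfaces with $\alpha,\beta\in V$. We call its image in $X$ a {\sl linear manifold} of {\sl dimension} $d:=\dim V$. It is an immersed $\SL_2(\R)$-invariant submanifold of real dimension $2d-1$, not necessarily closed. It is {\sl defined over a number field} if $V$ has a basis with algebraic coordinates.

For comparison we first recall the known rigidity theorem. Let $P$ be the group generated by $g_t$ and $u^+_y$.

\begin{thm}[{\cite[Theorem 1.4]{EM}}]\label{thm:EM}
Every ergodic $P$-invariant probability measure on $X$ is $\SL_2(\R)$-invariant, and is the affine measure on a properly immersed linear manifold.
\end{thm}

Invariance under $u^+$ means that $s^+=1$ and the conditional measures are Lebesgue. Our main result is that rigidity survives for fractal conditional measures of arbitrarily small dimension.

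\begin{thm}\label{thm:main}
If $s^+>0$ and $s^->0$, then $\mu$ is carried by a linear manifold $\mc M$ defined over a number field, whose dimension $d$ satisfies
\begin{equation}\label{eq:main}
h(\mu)=d-2+s^++s^-.
\end{equation}
\end{thm}

As the proof shows, $\mu$ has the largest possible entropy in every direction of $\mc M$ other than the two horocycle directions. For example, if $s^\pm>0$ and $h(\mu)\le1$, then $\mu$ lives on a single $\SL_2(\R)$-orbit. No assumption is made on the support of $\mu$, its monodromy or its Lyapunov spectrum.

One cannot ask $\mc M$ to be closed. Indeed, take a surface whose Veech group is non-elementary but not a lattice \cite{Mc}, and a Schottky subgroup with critical exponent $s$. Its Bowen--Margulis measure has $s^\pm=s$ and entropy $2s$, so \eqref{eq:main} holds only with $d=2$, and the orbit is not closed.

There is also a one-sided version. The Kontsevich--Zorich cocycle on $H^1$ has simple extreme exponents $1$ and $-1$, with Oseledets lines $\R\beta$ and $\R\alpha$. For an invariant measurable subbundle $V$ put
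\[
J^\pm(V):=\sum(1\pm\lambda),
\]
summing with multiplicity over the exponents $\lambda$ of $V$ that lie in $(-1,1)$. Let $V^+(\omega)$ be the span of the classes $\alpha$ of almost all points near $\omega$, with respect to the conditional measure on its unstable leaf. Define $V^-(\omega)$ in the same way, using $\beta$ and the stable leaf. These are invariant subbundles. Call $\mu$ {\sl isotropic} if the intersection form vanishes on $V^-$.

\begin{thm}\label{thm:one}
If $s^+>0$ and $\mu$ is not isotropic, then $\mu$ is carried by a linear manifold defined over a number field by a subspace $V$ such that
$h(\mu)=2s^++J^+(V)$.
If moreover the image of $V$ in $H^1(S;\R)$ is symplectic, then $s^-=s^+$.
\end{thm}

We do not know whether there are isotropic measures with $s^+>0$. There are none among $P$-invariant measures, so we obtain a new proof of the following part of Theorem \ref{thm:EM}. It contains \cite[Theorem 2.1]{EM}, whose proof takes up most of that paper. We do not reprove that the immersion is proper.

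\begin{cor}\label{cor:P}
An ergodic $P$-invariant probability measure is $\SL_2(\R)$-invariant and is carried by a linear manifold $\mc M$. Its conditional measures on the stable and unstable leaves of $\mc M$ are Lebesgue.
\end{cor}

For measures of large entropy there are no exceptions, and entropy determines dimension.

\begin{cor}\label{cor:dim}
If $h(\mu)>D-1$, then $s^+=s^-=1-\frac{D-h(\mu)}2$. If in addition $\mu$ has compact support, its unstable conditional measures have dimension $D-1-\frac{D-h(\mu)}2$.

Consequently, let $O$ be open with compact complement, and suppose that the largest invariant subset of $O^c$ has topological entropy $h_O>D-1$. Then, as $W$ runs over the unstable leaves,
\[
\sup_W\,\dim\big(\widetilde{\mc E}(O)\cap W\big)=D-1-\frac{D-h_O}2.
\]
The same holds for the set of points of $\mc E_1(O)$ with bounded forward orbit.
\end{cor}

All of the above is deduced from a theorem which compares the unstable entropy with the span of the {\sl stable} conditional measures.

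\begin{thm}\label{thm:tech}
Let $\mu$ be any ergodic $g_t$-invariant probability measure on $X$.
\begin{itemize}
\item[(a)] $h(\mu)\le 2s^++J^+(V^+)$. If equality holds and $s^+=1$, then the unstable conditional measures are Lebesgue measures along $V^+$.
\item[(b)] If $s^+>0$, then $h(\mu)\ge 2s^++J^+(V^-)$.
\item[(c)] $V^-$ is constant on the unstable conditional measures. If $s^+>0$ and $\alpha\in V^-$ almost everywhere, then $V^+=V^-$, and this subspace is almost everywhere defined over a number field.
\end{itemize}
\end{thm}

The proof of (b) does not use exponential drift. In a short range of scales, the coordinate of an unstable conditional measure in a given Oseledets direction is almost independent of the faster coordinates. The conditional measures on different leaves agree up to subexponential errors, but their Oseledets coordinates differ. Comparing two leaves, we find that adding an almost independent copy of the horocycle measure does not increase the entropy of the given coordinate. This forces that entropy to be maximal.

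Several ideas come from earlier work. Replacing unipotent invariance by recurrence goes back to Lindenstrauss \cite{Li}, see also \cite{EKL}; those results use a larger commuting action, which is absent here. The partial entropies are those of Ledrappier and Young \cite{LY}, and the comparison of leaves is a weak form of the asymptotic product structure of \cite{BPS}. Lemma \ref{lem:add} is a variant of the growth of entropy under convolution \cite{LMP,Ho}, combined with the resampling device from the entropic Balog--Szemer\'edi--Gowers lemma \cite{Ta}. For closed linear manifolds the number field was found by Wright \cite{Wr}.

The closest work in method concerns self-affine measures. After \cite{BHR}, Li, Pan and Zhang \cite{LPZ}, following Wu \cite{Wu}, used fibre measures of positive dimension in a short range of scales to show that the slow directions are full. They treat Bernoulli measures with simple Lyapunov spectrum under a transversality assumption. Here none of these three properties is available, and the failure of transversality is what produces $\mc M$.

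In \S\ref{sec:red} we derive the other results from Theorem \ref{thm:tech}. Section \ref{sec:aux} sets up a symbolic model and collects auxiliary facts. The independence of coordinates is established in \S\ref{sec:prod} and used in \S\ref{sec:sat} to bound the partial entropies from below. The proof is completed in \S\ref{sec:proof}.

\section{Theorem \ref{thm:tech} $\Rightarrow$ Theorems \ref{thm:main} and \ref{thm:one}}\label{sec:red}

Rotation by $\pi/2$ conjugates $g_t$ to $g_{-t}$ and exchanges the superscripts $\pm$. So every statement has a {\sl mirror} version, which we use freely. Note that $s^+>0$ implies $\beta\in V^+$, since then $V^+$ contains two points of the line $\alpha+\R\beta$. Likewise $s^->0$ implies $\alpha\in V^-$.

\begin{proof}[Proof of Theorem \ref{thm:one}]
The bundle $V^-$ is the sum of its intersections with the Oseledets spaces. All of these spaces except $\R\alpha$ lie in $\beta^\perp:=\{v:\la v,\beta\ra=0\}$. So if $\alpha\notin V^-$, then $V^-\subset\beta^\perp$ almost everywhere. As $V^-$ is constant on the stable conditional measures and is spanned by their classes $\beta$, the measure would then be isotropic. Thus $\alpha\in V^-$.

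By (c), $V:=V^+=V^-$ contains $\alpha$ and $\beta$ and takes countably many values in each chart. Hence $\mu$ is carried by countably many linear manifolds, and by ergodicity by one. Parts (a) and (b) give the entropy formula.

In the symplectic case the exponents of $V$ are symmetric about $0$, so $J^+(V)=J^-(V)$. The mirror of (a) gives $s^-\ge s^+>0$, and then the mirror of (b) gives $s^-\le s^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Both $V^+$ and $V^-$ contain $\alpha$ and $\beta$. So Theorem \ref{thm:one} and its mirror apply, and
$h(\mu)=2s^++J^+(V)=2s^-+J^-(V)$.
Since $J^+(V)+J^-(V)=2(d-2)$, averaging gives \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:P}]
By the Mautner phenomenon $\mu$ is ergodic for $g_t$, and $s^+=1$. By (c), the bundle $V^-+\R\alpha$ is $P$-invariant. We use \cite[Theorem A.3]{EM}, a consequence of Forni's variational formulas: the sum of the exponents of a $P$-invariant measurable subbundle of the Hodge bundle is non-negative. The kernel of $H^1\to H^1(S;\R)$ has zero exponents, so it follows that $J^+(V^-)\ge J^-(V^-)$. On the other hand, (b) and the mirror of (a) give
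\[
2+J^+(V^-)\le h(\mu)\le 2s^-+J^-(V^-).
\]
Hence $s^-=1$ and both inequalities are equalities. Theorem \ref{thm:main} provides $\mc M$, with $V^+=V^-$, and the equality case of (a) and of its mirror shows that the conditional measures are Lebesgue. In particular they are Lebesgue along $u^-$, so $\mu$ is $\SL_2(\R)$-invariant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dim}]
We have $J^\pm(V^\pm)\le J^\pm(H^1)=D-2$, so (a) and its mirror give $s^\pm>0$. By \eqref{eq:main} we get $d=D$, and by Theorem \ref{thm:one}, $h(\mu)=D-2+2s^+$ and $s^-=s^+$.

If $\mu$ has compact support, then near the support the flow agrees with a smooth flow on a closed manifold. By \cite[Theorem C$'$]{LY} the entropy is $\sum\chi_i\gamma_i$ and the unstable dimension is $\sum\gamma_i$. Here the $\chi_i$ are the distinct positive exponents of the flow, each $\gamma_i$ is at most the multiplicity of $\chi_i$, and $\gamma_1=s^+$. Our value of $h(\mu)$ forces $\gamma_i$ to be maximal for $i\ge2$. So the dimension is $D-2+s^+$.

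The lower bound for $\widetilde{\mc E}(O)$ now follows from the variational principle. It remains to bound from above the dimension of $K\cap\mc E_1(O)\cap W$, for $K$ compact and forward invariant. Every point of $K\cap\mc E_1(O)$ has a limit measure carried by $O^c$, hence of entropy at most $h_O$. By \cite[Theorem 2]{Bo}, for any $\eta>0$ this set can be covered by Bowen balls of a fixed small radius and arbitrarily large lengths $t_i$, with $\sum e^{-(h_O+\eta)t_i}\le1$.

Near $K$, the map $g_t$ is $O(e^{2t})$-Lipschitz and multiplies unstable volume by $e^{Dt}$, up to a bounded factor. So the intersection of a Bowen ball of length $t$ with a small piece of $W$ can be covered by $O(e^{-Dt}e^{2(D-1)t})$ balls of radius $e^{-2t}$. The dimension is therefore at most $(h_O+\eta+D-2)/2$.
\end{proof}

\section{Auxiliary facts}\label{sec:aux}

We write $H(\cdot\mid\cdot)$ for Shannon entropy and $I(\cdot\,;\cdot\mid\cdot)$ for mutual information. Implied constants may depend on $\mu$.

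\subsection{A symbolic model}
The following is a form of the standard coding by zippered rectangles \cite{Ve}, \cite[\S\S3--4]{AGY}; for arbitrary invariant measures see also \cite{BG}.

\begin{prop}\label{prop:code}
After passing to a finite cover of $X$ and an ergodic lift of $\mu$, one can identify $H^1$ with $\R^D$ and find open convex cones $C^\pm\subset\widehat C^\pm$ and a countable set $\mc S\subset\GL_D(\Z)$ preserving $\la\cdot,\cdot\ra$ with the following properties.
\begin{itemize}
\item[(i)] The closure of $\widehat C^\pm$ contains no line, the closure of $C^\pm$ lies in $\widehat C^\pm\cup\{0\}$, and $\la\cdot,\cdot\ra>0$ on $\widehat C^+\times\widehat C^-$.
\item[(ii)] The cones $B^{-1}C^+$, $B\in\mc S$, are disjoint subsets of $C^+$. The cones $BC^-$ are disjoint subsets of $C^-$.
\item[(iii)] $B^{-1}\widehat C^+\subset\widehat C^+$ and $B\widehat C^-\subset\widehat C^-$ for $B\in\mc S$. For some $L_0$, every product $B$ of $L_0$ elements of $\mc S$ satisfies $B^{-1}\widehat C^+\subset C^+$ and $B\widehat C^-\subset C^-$.
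\item[(iv)] The pairs $(\alpha,\beta)\in C^+\times C^-$ with $\la\alpha,\beta\ra=1=\sum\alpha_i$ parametrize a cross-section for $\mu$. For $\alpha\in B^{-1}C^+$ the first return map is $(\alpha,\beta)\mapsto(e^tB\alpha,e^{-t}B\beta)$, where $t$ is the return time.
\end{itemize}
\end{prop}

\begin{proof}
By Poincar\'e recurrence, almost every surface has no horizontal or vertical saddle connection. On a finite cover, such a surface is given by a permutation $\pi$, a length vector $\alpha\in\R_+^D$ and a vector $\beta$ in the suspension cone $\Theta_\pi$, uniquely up to Rauzy--Veech moves. In its forward Rauzy path every letter wins infinitely often \cite{MMY}. By \cite[Lemma 4.2]{AGY} this path contains a concatenation $\gamma_1\gamma_2$ of two strongly positive paths. This means that their matrices map the closures of the length cone (backwards) and of the suspension cone (forwards) into the corresponding open cones, apart from the origin.

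There are countably many choices, so by ergodicity one choice of $\gamma_1,\gamma_2$ serves for almost every orbit. Let $\pi$ be the end of $\gamma_1$, and put $\widehat C^+=\R^D_+$ and $\widehat C^-=\Theta_\pi$. Let $C^+$ be the cone of length vectors whose path starts with $\gamma_2$, and $C^-$ the cone of vectors whose backward path ends with $\gamma_1$. Then (i) holds, since $\la\alpha,\beta\ra$ is the area.

Let $\mc S$ consist of the matrices of those loops $\gamma$ for which $\gamma_1\gamma_2$ occurs in $\gamma_1\gamma\gamma_2$ exactly twice, at the beginning and at the end. These are the first return paths, which gives (iv). Property (ii) holds because $\alpha$ determines the forward path and $\beta$ the backward path. Any sufficiently long concatenation of such loops starts with $\gamma_2$ and ends with $\gamma_1$, which gives (iii).
\end{proof}

An ergodic lift is the normalized restriction of the full lift to an invariant set, and invariant sets are saturated by stable and unstable leaves modulo null sets. So lifting does not change the entropy, the exponents or the conditional measures.

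The return map is modelled by the shift $\sigma$ on $\Omega=\mc S^\Z$ with an ergodic measure $\nu$. For $x=(x_k)\in\Omega$ write
\[
p=(x_k)_{k<0},\quad \xi=(x_k)_{k\ge0},\quad \xi_n=(x_0,\dots,x_{n-1}),\quad B_n=x_{n-1}\cdots x_0.
\]
Let $\nu_p$ be the conditional measure given the past $p$. By (i) and (iii), products of $n$ symbols contract the Hilbert metrics of the cones by $O(\rho^n)$, for some $\rho<1$. So $p$ determines a unit vector $\beta(x)\in C^-$, and $\xi$ determines a ray in $C^+$. Let $\alpha(x)$ be the point of this ray with $\la\alpha(x),\beta(x)\ra=1$. Up to scaling, the laws of $\alpha$ under the measures $\nu_p$ are the unstable conditional measures of $\mu$.

Put $r_n:=\log|B_n\beta|$, $r:=r_1$ and $A_n:=e^{r_n}B_n$. These depend only on $(p,\xi_n)$, and
\[
A_n\alpha(x)=\alpha(\sigma^nx),\qquad A_n\beta(x)=e^{2r_n}\beta(\sigma^nx).
\]
The function $r$ differs from the return time by a bounded coboundary; let $\bar r>0$ be its mean. By (i), the sets $\{\alpha'\in C^+:\la\alpha',\beta\ra=1\}$ are uniformly bounded. Applying the cone contraction to $\beta+v$ and to $\alpha+v$ for small $v$, and using the invariance of the form, we get for all $v$
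\begin{equation}\label{eq:rankone}
\begin{aligned}
e^{-r_n}B_nv&=\la\alpha(x),v\ra\,\beta(\sigma^nx)+O(\rho^n|v|),\\
e^{-r_n}B_n^{-1}v&=\la v,\beta(\sigma^nx)\ra\,\alpha(x)+O(\rho^n|v|).
\end{aligned}
\end{equation}
In particular $\log\|x_0^{\pm1}\|$ is integrable. There are only polynomially many integer matrices of a given norm, so $H(x_0)<\infty$. By Abramov's formula $h_\nu:=H(x_0\mid p)=\bar r\,h(\mu)$.

\subsection{Partial entropies}
Let $\chi_1>\dots>\chi_q>\chi_{q+1}=0$ be the exponents of the cocycle $A_n$. They are the numbers $\bar r(1+\lambda)$, where $\lambda$ is a Kontsevich--Zorich exponent. Let $E_i(x)$ be the Oseledets spaces and $\pi_i$ the corresponding projections. By \eqref{eq:rankone}, $\chi_1=2\bar r$, $E_1=\R\beta$ and $E_{q+1}=\R\alpha$. The spaces
\[
W_i:=E_1+\dots+E_i,\qquad F_i:=E_i+\dots+E_{q+1}
\]
depend only on $p$ and only on $\xi$ respectively, and $W_q=\beta^\perp$. Let $Y_i$ be the orthogonal projection of $\alpha$ to the orthogonal complement of $W_i$, and put
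\[
h_i:=H(x_0\mid p,Y_i).
\]
Then $h_q=h_\nu$. Given $(p,\xi_k)$, the variables $Y_i(x)$ and $Y_i(\sigma^kx)$ determine each other. Hence
\begin{equation}\label{eq:chain}
H(\xi_{k_2}\mid p,\xi_{k_1},Y_i)=(k_2-k_1)h_i\qquad(k_1\le k_2).
\end{equation}
Let $\kappa_x$ be the law of $\alpha$ given $(p,Y_1)$. This is the horocycle conditional measure, on the line $\alpha(x)+\R\beta(x)$.

\begin{lem}\label{lem:s}
The pointwise dimension of $\kappa_x$ exists almost everywhere and equals $s^+=h_1/\chi_1$. If it is zero, then $\kappa_x$ is a point mass.
\end{lem}

\begin{proof}
By Birkhoff's theorem the cylinder $\xi_n$ has $\kappa_x$-measure $e^{-nh_1+o(n)}$. It lies within $O(e^{-2r_n})$ of $\alpha(x)$. Conversely, if $c$ is a small constant and $|y|\le ce^{-2r_{n+L_0}}$, then $A_{n+L_0}(\alpha+y\beta)\in\widehat C^+$. So $\alpha+y\beta$ lies in $B_n^{-1}C^+$, and hence in the cylinder. This gives the dimension. If $h_1=0$, then $(p,Y_1)$ determines $\xi$ by \eqref{eq:chain}.
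\end{proof}

In what follows $n\to\infty$. For random quantities, $U\lesssim U'$ means that for each $\delta>0$ one has $U\le e^{\delta n}U'$ with probability tending to $1$. For a vector $v$, let $[v]_b$ be $v$ rounded to the grid $e^{-b}\Z^D$. We say that $\mc O$ {\sl essentially determines} $U$ if $H(U\mid\mc O)=o(n)$. This holds for $U=[v]_b$ whenever $b=O(n)$, $|v|\le e^{O(n)}$ and some function $v'$ of $\mc O$ satisfies $|v-v'|\lesssim e^{-b}$.

\begin{lem}\label{lem:prec}
Let $Y$ be a measurable map from $\Omega$ to a separable metric space, let $k_1\le k_2=O(n)$, and let $\mc O$ be a random variable depending on $n$. Suppose that for each $\delta>0$ one can estimate $Y(\sigma^kx)$ from $(p,\xi_k,\mc O)$ with an error tending to $0$ in probability, uniformly in $k_1\le k\le k_2-\delta n$. Then
\[
H(\xi_{k_2}\mid p,\xi_{k_1},\mc O)\le(k_2-k_1)H(x_0\mid p,Y)+o(n).
\]
The hypothesis holds for $Y=Y_i$ if some function $\alpha'$ of $(p,\xi_{k_1},\mc O)$ satisfies $\la\alpha',\beta\ra=1$ and $|\pi_l(\alpha'-\alpha)|\lesssim e^{-\chi_lk_2}$ for all $l>i$.
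\end{lem}

\begin{proof}
Choose a finite partition $\mc Q$, with boundaries of measure zero for the law of $Y$, such that $H(x_0\mid p,\mc Q(Y))\le H(x_0\mid p,Y)+\delta$. For $k\le k_2-\delta n$, the cell $\mc Q(Y(\sigma^kx))$ can be guessed from $(p,\xi_k,\mc O)$ with probability tending to $1$. By Fano's inequality and stationarity,
\[
H(x_k\mid p,\xi_k,\mc O)\le H(x_0\mid p,Y)+\delta+o(1).
\]
The remaining symbols contribute at most $(\delta n+1)H(x_0)$. Sum over $k$ and let $\delta\to0$.

For the last claim, use $A_k\alpha'$ as the estimate. By Oseledets' theorem its distance from $\alpha(\sigma^kx)$ modulo $W_i$ is $\lesssim e^{-\chi_q(k_2-k)}$.
\end{proof}

\subsection{The spans of the conditional measures}
Let $V^+(p)$ be the span of $\alpha$ under $\nu_p$. Clearly $V^+(\sigma x)\subset x_0V^+(x)$. As $\nu$ is invariant and ergodic, equality holds and the dimension is constant. Define $V^-(\xi)$ symmetrically. For a linear functional $\phi$, let $\|\phi\|_p$ be the norm of its restriction to $V^+(p)$.

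\begin{lem}\label{lem:nc}
There are sets $K\subset\Omega$ of measure arbitrarily close to $1$ and constants $c,C>0$ such that, for almost every $p$, all $\delta>0$ and all $\phi$ with $\|\phi\|_p=1$,
\[
\nu_p\{x\in K:|\phi(\alpha(x))|\le\delta\}\le C\delta^c.
\]
\end{lem}

In particular $\nu_p$ gives no mass to proper subspaces of $V^+(p)$, so the present definition of $V^\pm$ agrees with that of the introduction.

\begin{proof}
Call $p$ good if $\nu_p\{|\phi(\alpha)|\ge3\eta\|\phi\|_p\}\ge\eta$ for all $\phi$. By compactness, for small $\eta$ the good pasts have measure greater than $1/2$. Choose $l$ so that, for any fixed past, $\alpha$ varies by at most $\eta$ on each cylinder of length $l$. Fix $C_0>\chi_1$. Let $K$ be the set of $x$ such that, for all $k\ge k_0$, one has $\max_{i\le k}\|A_i\|\le e^{C_0k}$ and at least half of the points $\sigma^ix$, $i<k$, have a good past. Then $\nu(K)\to1$ as $k_0\to\infty$.

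Reveal the symbols $x_0,x_1,\dots$ in turn. Call $i$ a trial if $\sigma^ix$ has a good past, $\|A_i\|\le\eta/\delta$, and none of the previous $l-1$ times was a trial. At a trial, $\phi\circ A_i^{-1}$ has norm at least $\delta/\eta$ on $V^+(\sigma^ix)$. So with conditional probability at least $\eta$, the next $l$ symbols lead to a cylinder on which $|\phi(\alpha)|>\delta$ almost surely. For small $\delta$, a point of $K$ has at least a constant times $\log(1/\delta)$ trials, and the lemma follows.
\end{proof}

\begin{lem}\label{lem:zero}
There are sets $K'\subset\Omega$ of measure arbitrarily close to $1$ such that $\{V^+(x):x\in K'\}$ can be covered by $e^{o(n)}$ balls of radius $e^{-n}$ in the Grassmannian.
\end{lem}

\begin{proof}
By the theorems of Shannon--McMillan--Breiman and Birkhoff, both $-\frac1n\log\nu(\xi_n)$ and $-\frac1n\log\nu_p(\xi_n)$ tend to $h_\nu$. Shrink the set $K$ of Lemma \ref{lem:nc} so that the convergence is uniform on it. Then at most $e^{nh_\nu+o(n)}$ words of length $n$ meet $K$. Let $K'$ be the set where $\nu_p(K)\ge1/2$, with a null set removed.

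Take pasts $p_1,\dots,p_M$ from $K'$ whose spaces $V^+(p_i)$ are $\rho^{n/2}$-separated, with $M\le\rho^{-cn/4}$. For $i\ne k$ there is a unit functional $\phi$ vanishing on $V^+(p_k)$ for which $\|\phi\|_{p_i}$ is at least a constant times $\rho^{n/2}$. On any word of length $n$ charged by $\nu_{p_k}$ we have $\phi(\alpha)=O(\rho^n)$. By Lemma \ref{lem:nc}, the part of $K$ in these words has $\nu_{p_i}$-measure $O(\rho^{cn/2})$.

So for large $n$, a part of $K$ of $\nu_{p_i}$-measure at least $1/4$ lies in words charged by no other $\nu_{p_k}$. There must be at least $e^{nh_\nu-o(n)}$ such words for each $i$, whence $M\le e^{o(n)}$. Applying this to subfamilies, we see that every $\rho^{n/2}$-separated family has size $e^{o(n)}$.
\end{proof}

\section{Independence of coordinates and an entropy estimate}\label{sec:prod}

In this section and the next we fix $2\le j\le q$. Let $g:=\min_i(\chi_i-\chi_{i+1})$ and $\varepsilon:=g/(2\chi_1)$, and put
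\[
t:=\chi_jn,\qquad T:=\varepsilon t,\qquad m:=\Big\lfloor\frac t{2\chi_1}\Big\rfloor,\qquad N:=\lfloor(1+\varepsilon)n\rfloor.
\]
We work between the scales $e^{-t}$ and $e^{-t-T}$. These choices give
\begin{equation}\label{eq:par}
gm=T+O(1),\quad \chi_jN=t+T+O(1),\quad \chi_{j+1}N\le t,\quad \chi_{j-1}n\ge t+2T.
\end{equation}

Let $\widehat F_i$ be the subspace of dimension $\dim F_i$ spanned by the least expanded singular directions of $B_m$. It depends only on $\xi_m$. Unit vectors of $F_i$ have images of norm $\lesssim e^{\chi_im}$ under $A_m$, while $\widehat F_i^\perp$ is expanded by at least $e^{\chi_{i-1}m-o(n)}$. So the distance from $\widehat F_i$ to $F_i$ is $\lesssim e^{-T}$.

Let $\ell_p$ be the projection onto $\widehat F_j$ along $W_{j-1}(p)$, followed by the orthogonal projection onto $\widehat F_j\cap\widehat F_{j+1}^\perp$. If this map is undefined or has norm greater than $n$, an event of probability $o(1)$, put $\ell_p=0$. Thus $\ell_p$ depends only on $(p,\xi_m)$, and
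\begin{equation}\label{eq:ell}
\ell_p=0\text{ on }W_{j-1},\qquad |v|\lesssim|\ell_pv|\lesssim|v|\text{ on }E_j,\qquad |\ell_pv|\lesssim e^{-T}|v|\text{ on }F_{j+1}.
\end{equation}

Choose $n'=O(n)$ with $n'\ge N$ and $\rho^{n'}\le e^{-2t}$. Let $a$ be a unit vector of $B_{n'}^{-1}C^+$ depending only on $\xi_{n'}$, so that $a=\alpha/|\alpha|+O(e^{-2t})$. Define
\[
\mc G:=(\xi_m,[a]_t),\qquad Z_p:=[\ell_pa]_{t+T},\qquad \Gamma:=(N-n)(h_j-h_{j-1}).
\]

\begin{prop}\label{prop:prod}
Both $H(Z_p\mid p,\mc G)$ and $H(Z_p\mid p,\mc G,\xi_n)$ equal $\Gamma+o(n)$.
\end{prop}

\begin{proof}
Given $p$, the variables $[a]_t$ and $[\alpha]_t$ essentially determine each other. Put $\varrho_p:=\la[a]_t,\beta(p)\ra=|\alpha|^{-1}+O(e^{-t})$. Since $\alpha\in F_{j+1}$ we have $|\ell_p\alpha|\lesssim e^{-T}$, and so $|\ell_pa-\varrho_p\ell_p\alpha|\lesssim e^{-t-T}$. We may therefore replace $\mc G$ by $(\xi_m,[\alpha]_t)$ and $Z_p$ by $Z:=[\ell_p\alpha]_{t+T}$.

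From $(p,\xi_k,[Y_j]_t)$, where $k\in\{n,N\}$, we can choose a vector $\alpha'\in B_k^{-1}C^+$ with $\la\alpha',\beta\ra=1$ and the given value of $[Y_j]_t$. Then $A_k(\alpha'-\alpha)=O(1)$, so
\begin{equation}\label{eq:cand}
|\pi_i(\alpha'-\alpha)|\lesssim e^{-\chi_ik}\ \ (i\le j),\qquad |\pi_i(\alpha'-\alpha)|\lesssim e^{-t}\ \ (i>j).
\end{equation}
By \eqref{eq:par} and \eqref{eq:ell}, it follows that $(p,\xi_n,[Y_j]_t)$ essentially determines $[\alpha]_t$, and that $(p,\xi_N,[Y_j]_t)$ essentially determines $Z$.

\smallskip
{\it Upper bound.} Let $\mc O:=(p,\xi_m,[Y_{j-1}]_t)$. It essentially determines $[Y_j]_t$, so
\[
H(Z\mid\mc O)=H(\xi_N\mid\mc O)-H(\xi_N\mid\mc O,Z)+o(n).
\]
Apply Lemma \ref{lem:prec} with $Y_{j-1}$ between the times $m$ and $n$, and with $Y_j$ between the times $n$ and $N$. This gives
\[
H(\xi_N\mid\mc O)\le(n-m)h_{j-1}+(N-n)h_j+o(n).
\]
The pair $(\mc O,Z)$ is a function of $(p,\xi_m,Y_{j-1})$, so \eqref{eq:chain} gives $H(\xi_N\mid\mc O,Z)\ge(N-m)h_{j-1}$. Hence $H(Z\mid\mc O)\le\Gamma+o(n)$. Since $(p,\mc G)$ essentially determines $\mc O$, we get $H(Z\mid p,\mc G)\le\Gamma+o(n)$.

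\smallskip
{\it Lower bound.} Let $\mc O':=(p,\xi_n,[Y_j]_t)$. By \eqref{eq:chain}, $H(\xi_N\mid\mc O')\ge(N-n)h_j$. From $(\mc O',Z)$ we can choose $\alpha'$ as above, with $k=n$, which also has the given value of $Z$. By \eqref{eq:ell} and \eqref{eq:cand} it satisfies $|\pi_j(\alpha'-\alpha)|\lesssim e^{-t-T}$. So Lemma \ref{lem:prec} applies with $Y_{j-1}$ between the times $n$ and $N$, and $H(\xi_N\mid\mc O',Z)\le(N-n)h_{j-1}+o(n)$. Therefore
\[
H(Z\mid\mc O')\ge I(Z;\xi_N\mid\mc O')\ge\Gamma-o(n).
\]
Since $\mc O'$ essentially determines $\mc G$, we get $H(Z\mid p,\mc G,\xi_n)\ge\Gamma-o(n)$.
\end{proof}

\begin{cor}\label{cor:up}
$h_j-h_{j-1}\le\chi_j\dim(V^+\cap E_j)$.
\end{cor}

\begin{proof}
Given $(p,\mc G)$, the vector $\alpha/|\alpha|$ lies in a ball of radius $O(e^{-t})$ in $V^+(p)$. This space is the sum of its intersections with the $E_i$. By \eqref{eq:ell}, all singular values of $\ell_p$ on it are $\lesssim1$, and all but $\dim(V^+\cap E_j)$ of them are $\lesssim e^{-T}$. So $H(Z_p\mid p,\mc G)\le T\dim(V^+\cap E_j)+o(n)$. Finally, $T=\chi_j(N-n)+O(1)$.
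\end{proof}

\section{A saturation result}\label{sec:sat}

We start with a lemma on sums of almost independent variables. Let $y$ be a bounded real random variable with law $\kappa$. Let $\mc F_\tau$, $\tau\ge0$, be countable partitions of its range which become finer as $\tau$ grows, the atoms of $\mc F_\tau$ having diameter at most $e^{-\tau}$. Call an atom of $\mc F_\tau$ {\sl $c$-spread} if the conditional law on it gives mass at most $1/2$ to every interval of length $ce^{-\tau}$. Put
\[
b:=\int_0^T\mathbb P\big(\mc F_\tau(y)\text{ is not $c$-spread}\big)\,d\tau.
\]

\begin{lem}\label{lem:add}
For all $c,\delta\in(0,1)$ there is $C=C(c,\delta)$ with the following property. Let $z,z'$ be random variables with finitely many values in $e^{-T}\Z$ such that $z-z'=[y]_T$. Let $\mc C$ be any random variable, and suppose that $I(y;\mc C,z)\le\iota$ and $I(y;\mc C,z')\le\iota$. Then
\[
H(z\mid\mc C)\ge(1-\delta)T-2b-C(1+\iota).
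\]
\end{lem}

\begin{proof}
Let $M$ be a large even integer and $l:=\frac12\log M$. Keeping $\mc C$ fixed, define a Markov chain starting at $z_0:=z$. For odd $k$, draw $(y_k,z_k)$ from the law of $(y,z')$ given $\mc C$ and $z=z_{k-1}$. For even $k$, draw it from the law of $(y,z)$ given $\mc C$ and $z'=z_{k-1}$. Each $y_k$ has law $\kappa$, and $(\mc C,z_M)$ has the law of $(\mc C,z)$. Also $z_M-z_0$ is within $Me^{-T}$ of $\mathsf S:=\sum_{k\le M}(-1)^ky_k$. Hence
\begin{equation}\label{eq:S}
H(z\mid\mc C)\ge H([\mathsf S]_T\mid\mc C,z_0)-O(l).
\end{equation}
Let $\mathsf P$ be the law of $(y_1,\dots,y_M)$ given $(\mc C,z_0)$, and let $\Delta$ be its relative entropy with respect to $\mathsf Q:=\kappa^{\otimes M}$. By the Markov property,
\[
\mathbb E\Delta=\sum_kI(y_k;\mc C,z_0,y_1,\dots,y_{k-1})\le M\iota.
\]

We now bound $H_{\mathsf P}([\mathsf S]_T)$ from below. Let $\tau_i:=\tau_0+il$, where $\tau_0\in[0,l)$ is chosen, by averaging, so that
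\[
l\sum_{\tau_i\le T}\mathbb P\big(\mc F_{\tau_i}(y)\text{ is not $c$-spread}\big)\le b.
\]
Let $\mathbf F_i$ be the product partition $(\mc F_{\tau_i})^M$. Let $\Delta_i$ be the $\mathsf P$-average of the relative entropy of $\mathsf P$ with respect to $\mathsf Q$ on $\mathbf F_{i+1}$, given $\mathbf F_i$. Then $\sum\Delta_i\le\Delta$.

Put $\mathsf S_i:=\mathbb E_{\mathsf Q}(\mathsf S\mid\mathbf F_{i+2})$ and $U_i:=[\mathsf S_i]_{\tau_i}$. We have $|\mathsf S-\mathsf S_i|\le Me^{-\tau_{i+2}}=e^{-\tau_i}$. So for $\tau_i\le T$, the value of $[\mathsf S]_T$ leaves $O(1)$ choices for $U_i$, and
\begin{align*}
H_{\mathsf P}([\mathsf S]_T)&\ge\sum_{\tau_i\le T}I_{\mathsf P}([\mathsf S]_T;\mathbf F_{i+1}\mid\mathbf F_i)\\
&\ge\sum_{\tau_i\le T}\big(H_{\mathsf P}(U_i\mid\mathbf F_i)-H_{\mathsf P}(U_i\mid\mathbf F_{i+1})-O(1)\big).
\end{align*}

Call an atom of $\mathbf F_i$ good if at least $M/2$ of its factors are $c$-spread. Under $\mathsf Q$ conditioned on a good atom, the $y_k$ are independent. By the Kolmogorov--Rogozin inequality \cite{Ro}, their signed sum lies in any given interval of length $ce^{-\tau_i}$ with probability $O(M^{-1/2})$. So each value of $U_i$ has probability $O(c^{-1}e^{-l})$. Since $U_i$ is $\mathbf F_{i+2}$-measurable,
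\[
H_{\mathsf P}(U_i\mid\mathbf F_i)\ge l\,\mathsf P(\text{good})-O_c(1)-\Delta_i-\Delta_{i+1}.
\]

Under $\mathsf Q$ conditioned on an atom of $\mathbf F_{i+1}$, the variable $\zeta:=e^{\tau_i}(\mathsf S_i-\mathsf S_{i-1})$ is a sum of $M$ independent centred variables, each confined to an interval of length $M^{-1/2}$. By Hoeffding's lemma $\mathbb E_{\mathsf Q}e^{|\zeta|}\le2e^{1/8}$ on this atom. The variational formula for relative entropy then gives $\mathbb E_{\mathsf P}|\zeta|\le\Delta_{i+1}+O(1)$. The entropy of an integer-valued variable is at most its mean modulus plus $O(1)$, and $\mathsf S_{i-1}$ is $\mathbf F_{i+1}$-measurable. So
\[
H_{\mathsf P}(U_i\mid\mathbf F_{i+1})\le\Delta_{i+1}+O(1).
\]

By Markov's inequality, the mean of $\mathsf P(\text{not good})$ is at most twice the probability that $\mc F_{\tau_i}(y)$ is not $c$-spread. Summing over $i$ and averaging over $(\mc C,z_0)$, we obtain
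\[
H([\mathsf S]_T\mid\mc C,z_0)\ge T-l-2b-O_c(1+T/l)-3M\iota.
\]
Combine this with \eqref{eq:S} and take $M$ large in terms of $c$ and $\delta$.
\end{proof}

\begin{prop}\label{prop:low}
If $s^+>0$, then $h_j-h_{j-1}\ge\chi_j\dim(V^-\cap E_j)$.
\end{prop}

\begin{proof}
Let $L:=\dim(V^-\cap E_j)$. We have to show that $\Gamma\ge LT-o(n)$.

\smallskip
{\it Step 1: several pasts.} Draw $\xi_{n'}$, and then draw pasts $\bp=(p_0,\dots,p_L)$ independently from the law of $p$ given $\xi_{n'}$. By conditional independence,
\begin{equation}\label{eq:pasts}
I(\xi_{n'};\bp)\le(L+1)I(\xi_{n'};p)=(L+1)\big(H(\xi_{n'})-n'h_\nu\big)=o(n).
\end{equation}
Write $\ell_i,Z_i,\varrho_i$ for $\ell_{p_i},Z_{p_i},\varrho_{p_i}$. The variables $Z_i$, $\mc G$ and $\xi_n$ are functions of $(p_i,\xi_{n'})$. By \eqref{eq:pasts}, conditioning on $\bp$ instead of $p_i$ changes the entropies in Proposition \ref{prop:prod} by $o(n)$. Thus for every $i$,
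\begin{equation}\label{eq:indep}
H(Z_i\mid\bp,\mc G)=\Gamma+o(n),\qquad I(\xi_n;\bp,Z_k\mid p_i,\mc G)=o(n)\quad(0\le k\le L).
\end{equation}

\smallskip
{\it Step 2: a basis.} Put $w_i:=\varrho_i\,\ell_0\beta(p_i)$ for $1\le i\le L$. By martingale convergence, the joint law of $(\widehat F_j,\widehat F_{j+1},W_{j-1}(p_0),\beta(p_1),\dots,\beta(p_L))$ converges weakly to the law obtained by using $F_j,F_{j+1}$ and pasts that are independent given the whole of $\xi$.

In the limit, $\ell_0$ has kernel $\sum_{i\ne j}E_i(p_0,\xi)$, so it maps $V^-(\xi)$ onto a space of dimension $L$. By the mirror of Lemma \ref{lem:nc}, the law of $\beta$ given $\xi$ charges no proper subspace of $V^-(\xi)$. So the limiting vectors $\ell_0\beta(p_i)$ are almost surely linearly independent.

Consequently, with probability tending to $1$, the vectors $w_1,\dots,w_L$ extend to a basis of $\R^D$ whose matrix and its inverse have norm at most $n$. Choose this basis as a function of $(\bp,\mc G)$, taking the standard basis on the exceptional event. Let $z_1,\dots,z_D$ be the coordinates of $e^t\ell_0a$ in it, rounded to $e^{-T}\Z$. They are essentially determined by $(\bp,\mc G,Z_0)$. Put $\mc C_i:=(\bp,\mc G,(z_k)_{k\ne i})$. By \eqref{eq:indep} and the chain rule,
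\[
\Gamma+o(n)\ge H(z_1,\dots,z_D\mid\bp,\mc G)\ge\sum_{i=1}^LH(z_i\mid\mc C_i).
\]
So it suffices to prove, for a fixed $1\le i\le L$, that
\begin{equation}\label{eq:goal}
H(z_i\mid\mc C_i)\ge T-o(n).
\end{equation}

\smallskip
{\it Step 3: a horocycle variable.} Draw a point $x'\in\Omega$ from $\nu$ conditioned on the values of $(p_i,\mc G,\xi_n)$, independently of everything else. Thus $x'$ has law $\nu$, has past $p_i$, and has the given $\mc G$ and $\xi_n$.

Let $e^{c_0}$ bound the lengths of the segments $C^+\cap(\alpha+\R\beta)$. For $\tau\ge0$ let $k(\tau)$ be the first $k\ge m$ with $2r_k(x')\ge t+\tau+c_0$. Put $\mc B:=(p_i,Y_1(x'),\xi_{k(0)}(x'))$ and write
\[
\alpha(x')=\alpha^0+e^{-t}y\,\beta(p_i),\qquad \alpha^0:=\mathbb E(\alpha(x')\mid\mc B).
\]
Given $\mc B$, the words $\xi_{k(\tau)}(x')$ define partitions $\mc F_\tau$ of the range of $y$ with atoms of diameter at most $e^{-\tau}$. In particular $|y|\le1$, so $\mc B$ essentially determines $\mc G$.

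By \eqref{eq:par} and Birkhoff's theorem, $m<k(0)\le k(T)\le n$ with probability tending to $1$. On this event, $k(\tau)=k$ implies $2r_{k-1}<t+\tau+c_0\le2r_k$. So such $\tau$ form a set of length at most $2|r(\sigma^{k-1}x')|$. The law of $y$ on its atom is then a copy of $\kappa_{\sigma^kx'}$, scaled by a factor of at least $e^{-\tau-c_0-2|r(\sigma^{k-1}x')|}$.

Since $s^+>0$, the measures $\kappa_x$ have no atoms. So the atom is $c$-spread unless $\sigma^{k-1}x'$ lies in a set $\Omega_c$, where $\nu(\Omega_c)\to0$ as $c\to0$. Hence the quantity $b$ of Lemma \ref{lem:add}, computed given $\mc B$, satisfies
\begin{equation}\label{eq:b}
\mathbb Eb\le2n\int_{\Omega_c}|r|\,d\nu+o(n).
\end{equation}

\smallskip
{\it Step 4: comparing two pasts.} The map $\Psi:=\ell_0-\ell_i$ vanishes on $\widehat F_j$, so it has norm $\lesssim e^{-T}$ on $F_j(x')$. The vectors $\alpha^*:=a/\la a,\beta(p_i)\ra$ and $\alpha(x')$ differ by $O(e^{-t})$. Both lie in $B_n^{-1}C^+$, so the component of their difference in $W_{j-1}(x')$ is $\lesssim e^{-\chi_{j-1}n}\le e^{-t-T}$. Therefore $|\Psi(\alpha^*-\alpha(x'))|\lesssim e^{-t-T}$.

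Also $|\Psi\alpha(x')|\lesssim e^{-T}$ and $\la a,\beta(p_i)\ra=\varrho_i+O(e^{-t})$. It follows that $|\Psi a-\varrho_i\Psi\alpha(x')|\lesssim e^{-t-T}$. Since $\ell_i\beta(p_i)=0$, this reads
\[
\big|(e^t\ell_0a-yw_i)-(e^t\ell_ia+e^t\varrho_i\Psi\alpha^0)\big|\lesssim e^{-T}.
\]
Put $z_i':=z_i-[y]_T$. The last estimate shows that $(\mc B,\bp,\mc G,Z_i)$ essentially determines $(\mc C_i,z_i')$. Recall that $(\bp,\mc G,Z_0)$ essentially determines $(\mc C_i,z_i)$.

For $k\in\{0,i\}$ we have
\begin{align*}
I(x';\bp,\mc G,Z_k\mid\mc B)&\le H(\mc G\mid\mc B)+I(x';\bp,Z_k\mid p_i,\mc G)\\
&=o(n)+I(\xi_n;\bp,Z_k\mid p_i,\mc G)=o(n).
\end{align*}
The first line holds because $\mc B$ and $\mc G$ are functions of $x'$ and $\mc B$ includes $p_i$. The second follows from the way $x'$ was drawn and from \eqref{eq:indep}. Thus $I(y;\mc C_i,z_i\mid\mc B)$ and $I(y;\mc C_i,z_i'\mid\mc B)$ are both $o(n)$.

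Apply Lemma \ref{lem:add} conditionally on $\mc B$, and integrate. By \eqref{eq:b},
\[
H(z_i\mid\mc C_i)\ge H(z_i\mid\mc C_i,\mc B)\ge(1-\delta)T-4n\int_{\Omega_c}|r|\,d\nu-o(n).
\]
Since $c$ and $\delta$ are arbitrary, \eqref{eq:goal} follows.
\end{proof}

\section{Proof of Theorem \ref{thm:tech}}\label{sec:proof}

\begin{proof}[Proof of parts {\rm(a)} and {\rm(b)}]
By Lemma \ref{lem:s},
\[
\bar r\,h(\mu)=h_q=2\bar rs^++\sum_{j=2}^q(h_j-h_{j-1}).
\]
For any invariant subbundle $V$ one has $\sum_{j=2}^q\chi_j\dim(V\cap E_j)=\bar rJ^+(V)$. So the two inequalities follow from Corollary \ref{cor:up} and Proposition \ref{prop:low}.

Suppose that equality holds in (a) and $s^+=1$. Let $\mc D(x)$ be the set of $\alpha'\in C^+\cap V^+(p)$ with $\la\alpha',\beta\ra=1$. The assumption says that $h_\nu$ is the mean logarithmic Jacobian of $A_1$ on $\mc D(x)$. Put
\[
f(x):=\vol\big(A_1^{-1}\mc D(\sigma x)\big)/\vol\mc D(x),
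\]
a function of $(p,x_0)$. Then $-\log f$ is non-negative and differs from the logarithmic Jacobian by a coboundary. So its mean is $h_\nu$, that is, $\int\log\big(f/\nu_p(x_0)\big)\,d\nu=0$.

By Proposition \ref{prop:code}(ii), $\int f/\nu_p(x_0)\,d\nu\le1$. Jensen's inequality forces $f=\nu_p(x_0)$ almost everywhere. Iterating, we see that $\nu_p$ agrees on all cylinders with the normalized volume on $\mc D(x)$. The diameters of the cylinders tend to $0$, so the two measures coincide.
\end{proof}

\begin{proof}[Proof of part {\rm(c)}]
For each $n$ let $\mc Q_n$ be a partition of the Grassmannian into $e^{O(n)}$ cells of diameter at most $e^{-n}$, such that each ball of radius $e^{-n}$ meets $O(1)$ cells.

\smallskip
{\it Step 1: $V^-$ is a function of the past.} Let $\mc O$ be the cell of $\mc Q_{Cn}$ containing $V^-(x)$, for a large integer $C$. By the mirror of Lemma \ref{lem:zero}, $H(\mc O)=o(n)$. Since $V^-(\sigma^kx)=B_kV^-(x)$, Lemma \ref{lem:prec} applies with $Y=V^-$ and gives
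\[
nh_\nu-o(n)\le H(\xi_n\mid p,\mc O)\le nH(x_0\mid p,V^-)+o(n).
\]
So $H(x_0\mid p,V^-)=h_\nu$. As in \eqref{eq:chain}, it follows that $H(\xi_n\mid p,V^-)=H(\xi_n\mid p)$ for all $n$. Thus $V^-$ is independent of $\xi$ given $p$. Being a function of $\xi$, it is therefore a function of $p$. This proves the first assertion of (c).

Now assume that $s^+>0$ and $\alpha\in V^-$. By what was just proved, $V^+\subset V^-$. Since $\beta\in V^+$, the mirror argument gives $V^-\subset V^+$. Write $V:=V^\pm$ and $d:=\dim V$.

\smallskip
{\it Step 2: many words with almost the same ends.} Take a set $K$ of measure close to $1$ on which Lemma \ref{lem:nc}, its mirror and Lemma \ref{lem:zero} hold. Then $V(K)$ meets at most $e^{k_n}$ cells of $\mc Q_n$, where $\sqrt n\le k_n=o(n)$. Put $m_n:=\lceil\sqrt{nk_n}\,\rceil$.

By Birkhoff's and Egorov's theorems there is a set $K_1\subset K$ of nearly the same measure with the following property. For all large $n$ and all $y\in K_1$ there is $m\in[m_n,2m_n]$ such that $y':=\sigma^{-m}y$ lies in $K$ and $M_y:=B_m(y')$ satisfies $\|M_y^{\pm1}\|\le e^{O(m)}$.

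By the Borel--Cantelli lemma, for almost every $x\in K_1$ and all large $n$, the points $y\in K_1$ with $V(y)$ in the same cell as $V(x)$ have measure at least $e^{-2k_n}$. Fix such an $x$. By pigeonholing we get one value of $m$ and a set $\mc Y$ of such points $y$, of measure at least $e^{-4k_n}=e^{-o(m)}$, for which all the $V(y')$ lie in a single cell. Note that $m=o(n)$.

Fix $y_0\in\mc Y$ and a constant $\eta>0$ that is small in terms of $\rho$ and $D$. We choose $y_1,\dots,y_d\in\mc Y$ successively so that each of the quantities
\[
|\la\alpha(y_i'),\alpha(y_0')\ra|,\qquad |\la\beta(y_i),\beta(y_0)\ra|,\qquad \operatorname{dist}\big(\beta(y_i),\operatorname{span}\{\beta(y_k):1\le k<i\}\big)
\]
is at least $e^{-\eta m}$. To see that this is possible, note that for $y\in\mc Y$ the functional $\la\cdot,\alpha(y_0')\ra$ has norm bounded below on $V(y')$, because $\beta(y')\in V(y')$. The functional $\la\cdot,\beta(y_0)\ra$ has norm bounded below on $V(y)$, because $\alpha(y)\in V(y)$. For the third quantity, use the scalar product with a unit vector of $V(x)$ orthogonal to the earlier $\beta(y_k)$. By Lemma \ref{lem:nc} and its mirror, each condition therefore excludes a subset of $\mc Y$ of measure $O(e^{-c\eta m})$.

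\smallskip
{\it Step 3: algebraic approximation.} Let $R_i:=M_{y_i}M_{y_0}^{-1}\in\GL_D(\Z)$. By \eqref{eq:rankone}, $R_i$ is a multiple of a map
\[
v\mapsto\la\alpha(y_i'),\alpha(y_0')\ra\,\la v,\beta(y_0)\ra\,\beta(y_i)+O(\rho^m|v|).
\]
The main term has rank one, with an eigenvalue of modulus at least $e^{-2\eta m}$. So $R_i$ has a simple real eigenvalue whose modulus is at least twice that of all the others. The corresponding spectral projection is
\[
\Pi_iv=\frac{\la v,\beta(y_0)\ra}{\la\beta(y_i),\beta(y_0)\ra}\,\beta(y_i)+O(\rho^{m/2}|v|).
\]
Since $|\det R_i|=1$, this eigenvalue has modulus at least $1$. Hence $\Pi_i$ is a polynomial in $R_i$ of degree less than $D$ with bounded coefficients.

By the choice of $\mc Y$, the matrix $R_i$ maps $V(x)$ to a subspace within $e^{-n+O(m)}$ of $V(x)$. So the eigenvector $v_i:=\Pi_i\alpha(x)$ lies within $e^{-n+O(m)}$ of $V(x)$. It is within $O(\rho^{m/2})$ of a multiple of $\beta(y_i)$ whose length is bounded below, so $|v_1\wedge\dots\wedge v_d|\ge e^{-O(m)}$. Therefore $V_n:=\operatorname{span}(v_1,\dots,v_d)$ is within $e^{-n+o(n)}$ of $V(x)$.

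The space $V_n$ is spanned by eigenvectors for simple eigenvalues of integer matrices of norm $e^{o(n)}$. Using adjugate matrices, we can take its Pl\"ucker coordinates to be algebraic integers in a field of degree at most $D^D$, with all conjugates at most $e^{o(n)}$. By Liouville's inequality, $V_n$ and $V_{n+1}$ are either equal or at distance at least $e^{-o(n)}$. So they are equal for all large $n$, and then $V(x)=V_n$ is defined over a number field. Since $\nu(K_1)$ can be taken arbitrarily close to $1$, the proof is complete.
\end{proof}

\end{document}
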